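\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hm}{\hat m}
\newcommand{\hh}{\hat h}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\atanh}{atanh}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Replica symmetry around the Nishimori line in diluted and fully connected Boltzmann machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Replica symmetry is shown to persist off the Nishimori line. For the $\pm J$ spin glass on a sparse random graph of any mean degree, every ordered point of the line has an open neighborhood in which the overlap concentrates and the pressure is given by the Bethe formula. The same holds for diluted machines with any number of layers, under a bound on the strength of the couplings. For fully connected machines the analogous result holds with no such bound.
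\end{abstract}

\textbf{keywords}: Deep Boltzmann machines, Nishimori line, Diluted spin glasses, Replica symmetry, Mismatched inference

\section{Introduction}

A Boltzmann machine with several layers is a multi-species Ising spin glass. It is called deep when only consecutive layers interact, and its interaction matrix is then indefinite. Alberici, Camilli, Contucci and Mingione \cite{ACCM} solved the fully connected deep machine on the Nishimori line. They asked whether the replica symmetric solution survives when the disorder is moved away from the line. The obstacle is that replica symmetry on the line comes from exact identities \cite{Nish,BP}, which fail under arbitrarily small perturbations.

For fully connected models, variational formulas are now available without convexity \cite{CIM,BM}. They are infinite dimensional and do not by themselves locate the replica symmetric region. That region is known to contain a high temperature regime \cite{CI}, and it is much better understood for a single layer \cite{Chen,Lop}. Far less is known at finite connectivity \cite{VB}, where even the replica symmetric order parameter is a probability law \cite{MP}. The cavity method predicts a replica symmetric ferromagnetic phase around the Nishimori line \cite{KT,CKR}. Rigorous solutions cover high temperature \cite{GT,Tal}, unfrustrated couplings \cite{DM}, and the line itself \cite{CKPZ,YP}. We know of no earlier solution of a frustrated diluted model, at arbitrary fixed degree, on an open subset of its ordered phase.

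Here we give such a solution, and we also answer the stability question of \cite{ACCM} in the zero-field ordered phase. The result has two readings. In Statistical Mechanics it says that no glassy phase touches the ordered part of the line, however close one is to the multicritical point. In inference it says that a posterior built on a slightly wrong noise level is still described by a belief propagation fixed point, and it gives the exact error of that posterior. See \cite{CCM} for this mismatched problem with one fully connected layer.

The proof has three ingredients.
\begin{itemize}
\item An information-theoretic differential inequality shows that on the line the overlap concentrates exponentially. Hence it remains almost concentrated off the line. For one fully connected layer, overlap bounds of this type come from the Franz--Parisi potential \cite{EKJ}.
\item The linearized cavity recursion contracts in a weighted $L^2$ norm. The weight is a positive definite function, which gives a favorable sign to the correlations between different branches. The same estimate yields uniqueness of the fixed point on the line, by the potential method of \cite{ACGP}. For one layer that uniqueness is due to Yu and Polyanskiy \cite{YP}.
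\item A cavity expansion of the spin covariances, in the spirit of Talagrand \cite{Tal}, turns approximate concentration into exact concentration.
\end{itemize}

Section \ref{s2} defines the models and states the results. Section \ref{s3} studies the Nishimori line and deduces a priori bounds near it. The theorems are proved in Section \ref{s4}, and Section \ref{s5} lists what remains open.

\section{Definitions and results}\label{s2}

Split $N$ sites into layers $L_1,\dots,L_K$ of sizes $N_r$, with $N_r/N\to\alpha_r>0$. The \emph{architecture} is a connected graph on $\{1,\dots,K\}$ with at least one edge, loops being allowed. It is a path for the deep machine and a single loop for the one-layer model. The matrices $c,\theta,\beta,\mu,v$ below are symmetric, positive on the edges of this graph and zero elsewhere. For $\sigma\in\{-1,1\}^N$ let
\[
H_N(\sigma):=-\sum_e J_e\,\sigma_{i(e)}\sigma_{j(e)},\qquad p_N:=\frac1N\log\sum_\sigma e^{-H_N(\sigma)} .
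\]
We consider two ensembles of independent couplings.
\begin{itemize}
\item[(D)] \emph{Diluted}, with parameters $\lambda=(\alpha,c,\theta,\beta)$. Distinct sites $i\in L_r$ and $j\in L_s$ are joined by a Poisson$(c_{rs}/N)$ number of edges. Each edge carries $J_e=\beta_{rs}\tau_e$, where $\tau_e=\pm1$ has mean $\theta_{rs}<1$. We set $d_{rs}:=c_{rs}\alpha_s$ and $A_{rs}:=d_{rs}\theta_{rs}^2$.
\item[(F)] \emph{Fully connected}, with parameters $\lambda=(\alpha,\mu,v)$. Each ordered pair in $L_r\times L_s$ carries $J_e\sim\mathcal N(\mu_{rs}/2N,v_{rs}/2N)$. We set $A_{rs}:=\mu_{rs}\alpha_s$ and $B_{rs}:=v_{rs}\alpha_s$.
\end{itemize}
The Nishimori line is $\beta=\hat\beta:=\atanh\theta$ in (D) and $v=\mu$ in (F). A point of the line is \emph{ordered} if the spectral radius $\rho(A)$ exceeds $1$. The magnetizations and overlaps are
\[
M_r(\sigma):=\frac1{N_r}\sum_{i\in L_r}\sigma_i,\qquad R_r(\sigma,\sigma'):=\frac1{N_r}\sum_{i\in L_r}\sigma_i\sigma_i' .
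\]
The Gibbs measure $\Gamma$ is invariant under the global spin flip. We write $\Gamma_+$ for $\Gamma$ conditioned on $M_1>0$, and $\langle\cdot\rangle$ for averages over replicas drawn from $\Gamma_+$. We set $m_i:=\langle\sigma_i\rangle$.

In (D) the order parameter is a family $P=(P_r)$ of laws on $[-1,1]$. Let $p_{rs}:=\tau\tanh(\beta_{rs})\,m_s$, where $m_s\sim P_s$ and $\tau$ is a sign of mean $\theta_{rs}$. Let $p_{rs,k}$ be copies of $p_{rs}$, let $D_{rs}$ be Poisson$(d_{rs})$, and take all these variables independent. The cavity map and the Bethe functional are
\begin{align}
(\mathcal T_\beta P)_r&:=\text{law of }\ \tanh\sum_s\sum_{k\le D_{rs}}\atanh p_{rs,k}\,,\label{cav}\\
\mathcal B(P)&:=\sum_r\alpha_r\,\E\log\sum_{\sigma=\pm1}\prod_s\prod_{k\le D_{rs}}(1+\sigma p_{rs,k})\nonumber\\
&\qquad+\sum_{r,s}\frac{\alpha_rd_{rs}}2\Big(\log\cosh\beta_{rs}-\E\log(1+p_{rs}m_r)\Big),\label{bethe}
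\end{align}
where $m_r\sim P_r$ is independent of $p_{rs}$.

A measure on vectors $(\hm,\zeta)\in[-1,1]\times\R^n$, $n\ge0$, is called \emph{symmetric} if it equals $1+\hm$ times a measure that is invariant under the global change of sign. A family $P$ is \emph{nonzero} if some $P_r$ differs from $\delta_0$.

\begin{theorem}[Solution of the diluted machine]\label{t1}
Let $\lambda_0$ be an ordered point of the Nishimori line of \emph{(D)}. Assume that $K=1$, or that $\theta_{rs}^2\le2/3$ for all $r,s$. Then the following holds for every $\lambda$ in an open neighborhood of $\lambda_0$.
\begin{enumerate}
\item The map $\mathcal T_{\hat\beta}$ has exactly one nonzero symmetric fixed point $\hat P$. The iterates $\mathcal T_\beta^n\hat P$ converge weakly to a fixed point $P$ of $\mathcal T_\beta$, and $\int m\,dP_r>0$ for all $r$.
\item $p_N\to\mathcal B(P)$ almost surely and in mean.
\item The empirical law of $(m_i)_{i\in L_r}$ converges to $P_r$ in probability, and
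\[
\E\Big\langle\Big(M_r-\int m\,dP_r\Big)^2+\Big(R_r-\int m^2\,dP_r\Big)^2\Big\rangle\longrightarrow0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $K=1$ this is the $\pm J$ model on the Erd\H os--R\'enyi graph of mean degree $d$. The theorem solves it on an open subset of the $(\theta,\beta)$ plane that contains the whole arc $\tanh\beta=\theta$, $d^{-1/2}<\theta<1$. For $K>1$ the bound on $\theta$ allows any fraction of negative couplings between $9.2\%$ and $50\%$. It is used only in Lemma \ref{l5}.
\end{remark}

In the inference reading, $\theta$ is the true reliability of the observations and $\tanh\beta$ is the reliability assumed by the statistician. Up to the global sign, the mean square error of the resulting posterior mean in layer $r$ tends to $\int(1-m)^2dP_r$.

\begin{proposition}\label{p2}
In the neighborhood of Theorem \ref{t1},
\[
0\le\sum_r\alpha_r\int(1-m)^2\,d(P_r-\hat P_r)\le C\max_{r,s}|\beta_{rs}-\hat\beta_{rs}|^2 .
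\]
\end{proposition}

For (F) let $z$ be a standard Gaussian variable and $F(y):=\E\tanh(y+z\sqrt y)$. If $\rho(A)>1$, the equation $x=F(Ax)$, read componentwise, has a unique positive solution (see Lemma \ref{l7}).

\begin{theorem}[Solution of the fully connected machine]\label{t3}
Let $\lambda_0$ be an ordered point of the Nishimori line of \emph{(F)}, and let $x$ be the positive solution at $\lambda_0$. For every $\lambda$ in an open neighborhood of $\lambda_0$ the equations
\begin{equation}\label{rs}
\bar m_r=\E\tanh y_r,\qquad\bar q_r=\E\tanh^2y_r,\qquad y_r:=(A\bar m)_r+z\sqrt{(B\bar q)_r}
\end{equation}
have a unique solution near $(x,x)$. Moreover $\E\langle|M-\bar m|^2+|R-\bar q|^2\rangle\to0$, and $p_N$ converges almost surely and in mean to
\begin{equation}\label{prs}
\sum_r\alpha_r\E\log2\cosh y_r+\sum_{r,s}\alpha_r\alpha_s\Big[\frac{v_{rs}}4(1-\bar q_r)(1-\bar q_s)-\frac{\mu_{rs}}2\bar m_r\bar m_s\Big].
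\end{equation}
\end{theorem}

\section{Preliminary results}\label{s3}

Throughout, $\lambda_0$ is as in Theorem \ref{t1} or Theorem \ref{t3}. Constants $c_0,C>0$ may change from line to line. They depend only on $\lambda_0$ and on their subscripts.

\subsection{The reference model and the Nishimori identities}

To each $\lambda$ we attach a \emph{reference model} on the Nishimori line, with an auxiliary field of intensity $\chi\ge0$.
\begin{itemize}
\item In (D) we keep the graph and the signs and replace $\beta$ by $\hat\beta$. Each site receives a Poisson$(\chi)$ number of fields $\pm\atanh\frac12$, whose signs have mean $\frac12$.
\item In (F) we keep the underlying standard Gaussian variables and replace $v$ by $\mu$. Each site receives a field $\mathcal N(\chi,\chi)$.
\end{itemize}
The reference parameters are $\vartheta=(\alpha,c,\theta,\chi)$ or $\vartheta=(\alpha,\mu,\chi)$. We denote by $\vartheta_0$ their value for $\lambda=\lambda_0$ and $\chi=0$. The reference Gibbs measure is $\hat\Gamma$, its spin averages are $\hm_i$, and its pair correlations are $f^*_{ij}$. The distance from the line is $\delta:=\max|\beta-\hat\beta|$, respectively $\delta:=\max|\sqrt v-\sqrt\mu|$.

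We use the gauge transformation \cite{Nish}. Take $X$ uniform in $\{-1,1\}^N$, multiply each coupling by $X_iX_j$ and each field by $X_i$, and call $Y$ the result. The map $\sigma\mapsto(X_i\sigma_i)_i$ turns $\hat\Gamma$ into the posterior law of $X$ given $Y$. It turns $\Gamma$ into a measure that depends only on $Y$. We call this the \emph{planted picture}. It gives the Nishimori identity
\begin{equation}\label{nish}
\text{the law of $R$ under $\E\,\hat\Gamma^{\otimes2}$ is the law of $M$ under $\E\,\hat\Gamma$.}
\end{equation}

\subsection{The one-body system and its fixed points}

This subsection concerns (D). Let $(u_k,y_k)$ be the points of a Poisson process with finite intensity $\Pi$, with $u$ bounded and $\int y^2d\Pi<\infty$. Put $p=\tanh u$ and assume that $\Pi$ is symmetric as a measure on $(p,y)$. Let $\hh:=\sum_ku_k$, $\hm:=\tanh\hh$ and $q:=\E\hm^2$. For $0\le a<1$ define
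\[
V(a):=\E\frac{1-\hm^2}{1-a\hm^2},\qquad U(a):=\E\frac{\hm^2}{1-a\hm^2},\qquad S(a):=\int\frac{p^2}{1-ap^2}\,d\Pi ,
\]
so that $V(a)=1-(1-a)U(a)$.

\begin{lemma}\label{l4}
The law of $\hm$ is symmetric, and:
\begin{enumerate}
\item[(i)] if $S(0)>0$ then $V(a)S(a)<U(a)$, and in particular $(1-q)S(0)<q$;
\item[(ii)] $V(a)\sqrt{1-a}\le1-q$;
\item[(iii)] $\E\big[(1-\hm^2)\big(\sum_ky_k\big)^2\big]\le\int(1-p^2)\,V(p^2)\,y^2\,d\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The measure $\tilde\Pi:=e^{-u}\Pi$ is even. Let $G$ be $e^{-h}$ times the law of $\hh$. Its Fourier transform is
\[
\hat G(t)=\exp\Big(\int\cos(tu)\,d\tilde\Pi-|\Pi|\Big)>0 .
\]
Thus $G$ is even, which is the symmetry of $\hm$. Also $\sech x=\int e^{itx}g(t)\,dt$ with $g>0$. The addition formula for $\cosh$ gives
\begin{equation}\label{conv}
(G*\sech)(u)=\sech(u)\,V(\tanh^2u).
\end{equation}
This function has a positive Fourier transform, so it is maximal at $u=0$. This proves (ii).

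By the Mecke formula the left side of (iii) equals
\[
\int y^2\,\E\sech^2(u+\hh)\,d\Pi+\iint yy'\,\E\sech^2(u+u'+\hh)\,d\Pi\,d\Pi .
\]
Write both terms with $\tilde\Pi$ and $G$, and average over the global change of sign. This turns $e^x\sech^2x$ into $\sech x$. The first term becomes $\int y^2\,(G*\sech)(u)\,d\tilde\Pi$, which is the right side of (iii) by \eqref{conv}. The second becomes
\[
\int g(t)\hat G(t)\Big(\int ye^{itu}d\tilde\Pi\Big)^2dt=-\int g(t)\hat G(t)\Big(\int y\sin(tu)\,d\tilde\Pi\Big)^2dt\le0 .
\]

For (i), let $X=\pm1$ have mean $\pi=\sqrt a$ and suppose that the points $Xp_k$ are observed. The minimal mean square error on $X$ is $(1-a)V(a)$. Let $T:=\sum_k\psi(Xp_k)$ with $\psi(p)=p/(1+\pi p)$. By the symmetry of $\Pi$,
\[
\E[T|X]=\mathrm{const}+X S(a),\qquad\E\,\mathrm{Var}(T|X)=S(a).
\]
So the best affine function of $T$ has error $(1-a)/(1+(1-a)S(a))$. That estimator is unbounded, so it is not the posterior mean. Hence $V(a)\,(1+(1-a)S(a))<1$, which is (i).
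\end{proof}

Let $\hat{\mathcal T}_\vartheta$ be the map $\mathcal T_{\hat\beta}$ with the auxiliary fields added inside the hyperbolic tangent. Order symmetric laws by the convex order of the underlying even measures. This is the degradation order of binary symmetric channels. The map $\hat{\mathcal T}_\vartheta$ preserves symmetry and this order. Its iterates from $\delta_0$ and from $\delta_1$ converge to its minimal and maximal fixed points \cite[Chapter 4]{RU}.

A symmetric fixed point defines a one-body system for each layer, and so defines $V_r,U_r,S_r,q_r$. Put
\[
k_{rs}(a):=\theta_{rs}^2\,\frac{1-a}{1-\theta_{rs}^2a}\,V_r(\theta_{rs}^2a),\qquad a\in[0,1].
\]
We call the fixed point \emph{stable} if there are $\omega_r>0$ and $\kappa<1$ such that
\begin{equation}\label{stab}
\sum_r\omega_r\,d_{rs}\,k_{rs}(a)\le\kappa\,\omega_s\qquad\text{for all $s$ and all }a\in[0,1].
\end{equation}

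\begin{lemma}\label{l5}
At $\vartheta_0$ every nonzero symmetric fixed point is stable.
\end{lemma}

\begin{proof}
Here $S_r(0)=(Aq)_r$. By Lemma \ref{l4}(i) and the connectedness of the architecture, all $q_r$ are positive.

Let $K=1$ and $a<1$. We have
\[
S(a)=d\theta^2U(\theta^2a)\ge d\theta^2\,\frac{1-a}{1-\theta^2a}\,U(a),
\]
and $V$ is increasing. So $d\,k(a)\le S(a)V(a)/U(a)<1$. Since $k$ is continuous and $k(1)=0$, we get $\max_a d\,k(a)<1$.

Let $\theta_{rs}^2\le2/3$ for all $r,s$. Then $(1-\theta_{rs}^2a)^{3/2}\ge1-a$, so Lemma \ref{l4}(ii) gives $k_{rs}\le\theta_{rs}^2(1-q_r)$. Choose $\omega_r=\alpha_r(Aq)_r$ and $\kappa=\max_r(1-q_r)(Aq)_r/q_r$, which is less than $1$ by Lemma \ref{l4}(i). The left side of \eqref{stab} is then at most $\kappa\sum_r\alpha_rq_rA_{rs}=\kappa\omega_s$.
\end{proof}

\begin{lemma}\label{l6}
For $\vartheta$ near $\vartheta_0$ the map $\hat{\mathcal T}_\vartheta$ has exactly one nonzero symmetric fixed point $\hat P(\vartheta)$. It is weakly continuous in $\vartheta$, and it satisfies \eqref{stab} with $\omega$ and $\kappa$ independent of $\vartheta$.
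\end{lemma}

\begin{proof}
We first show that a stable fixed point $P$ equals the maximal one, $P'$. Let $\phi$ be the function with $\phi''(m)=1/(1-m^2)$ and $\phi(0)=\phi'(0)=0$. Let $\hm$ have the $r$-th law of $\hat{\mathcal T}_\vartheta((1-t)P+tP')$, and put
\[
\phi_{r,t}(p):=\E\Big[(1+p\varsigma\hm)\,\phi\Big(\frac{p+\varsigma\hm}{1+p\varsigma\hm}\Big)\Big],
\]
where $\varsigma$ is an independent uniform sign. Differentiating in the Poisson intensity gives
\begin{equation}\label{pot}
\int\phi\,d(P_r'-P_r)=\int_0^1dt\sum_sd_{rs}\int\phi_{r,t}(\theta_{rs}m)\,d(P_s'-P_s).
\end{equation}
A direct computation gives $\phi_{r,t}''(p)=V_{r,t}(p^2)/(1-p^2)$, where $V_{r,t}$ is the function $V$ of this $\hm$. The integrand defining $V$ is concave in $\hm$, so $V_{r,t}\le V_r$. By \eqref{stab} the even function $\sum_r\omega_rd_{rs}\phi_{r,t}(\theta_{rs}m)-\kappa\omega_s\phi(m)$ is therefore concave. Summing \eqref{pot} against $\omega_r$, we find that the nonnegative number $\sum_r\omega_r\int\phi\,d(P'_r-P_r)$ is at most $\kappa$ times itself. Since $\phi$ is strictly convex, $P=P'$.

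Next, any nonzero symmetric fixed point satisfies $q_r\ge(Aq)_r/(1+(Aq)_r)$ by Lemma \ref{l4}(i). Pairing with the left Perron vector of $A$ and using $\rho(A)>1$ gives $\max_rq_r\ge c_0$ for $\vartheta$ near $\vartheta_0$. Hence limits of nonzero fixed points are nonzero fixed points. Such points exist for $\chi>0$, and so also for $\chi=0$.

By Lemma \ref{l5} and the first step there is exactly one of them at $\vartheta_0$. By compactness, all nonzero symmetric fixed points at nearby $\vartheta$ are close to it. They therefore satisfy \eqref{stab} with the same $\omega$ and a slightly larger $\kappa$, so they are maximal. Continuity follows from uniqueness.
\end{proof}

\subsection{The reference model in the thermodynamic limit}

Write $q_r(\vartheta):=\int m^2d\hat P_r(\vartheta)$ in (D). In (F) let $q(\vartheta)$ be the positive solution of $q=F(Aq+\chi)$. Put $q^0:=q(\vartheta_0)$. For a random array $f=(f_{ij})$ with entries in $[-1,1]$ define the \emph{score}
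\[
\ell(f):=\sum_{i<j}\frac{c_{ij}}{N^2}\,\E\log(1+\theta_{ij}\tau f_{ij})\quad\text{in (D)},\qquad
\ell(f):=\sum_{i,j}\frac{\mu_{ij}}{2N^2}\,\E\Big[f_{ij}-\frac{f_{ij}^2}2\Big]\quad\text{in (F)}.
\]
Here the parameters are those of the layers of $i$ and $j$, and $\tau$ is a fresh sign of mean $\theta_{ij}$.

\begin{lemma}\label{l7}
For $\vartheta$ near $\vartheta_0$ the vector $q(\vartheta)$ is well defined, positive and continuous. If also $\chi>0$, then as $N\to\infty$:
\begin{enumerate}
\item[(i)] $N^{-2}\sum_{i,j}\E(f^*_{ij}-\hm_i\hm_j)^2\to0$, and the averages of $\hm_i$ and of $\hm_i^2$ over $L_r$ tend to $q_r(\vartheta)$ in probability. In \emph{(D)} the empirical law of $(\hm_i)_{i\in L_r}$ tends to $\hat P_r(\vartheta)$.
\item[(ii)] $\ell(f^*)$ has a limit, which is continuous in $\vartheta$ up to $\chi=0$.
\item[(iii)] For each $\varepsilon>0$, $\liminf_N\mathbb P(\hm_i>1-\varepsilon)$ is bounded below uniformly in a neighborhood of $\vartheta_0$.
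\end{enumerate}
\end{lemma}

\begin{proof}
In (D), work in the planted picture. Compare the posterior mean of $X_i$ given the data within distance $k$ with the one obtained when $X$ is also revealed at distance $k$. The second is also the posterior mean given all of $Y$ and the revealed spins. So the true posterior mean lies between the two in the sense of nested $L^2$ projections. The neighborhoods converge to Poisson trees, and the two laws converge to the $k$-th iterates of $\hat{\mathcal T}_\vartheta$ from $\delta_0$ and from $\delta_1$.

For $\chi>0$ both sequences of iterates tend to $\hat P(\vartheta)$, by Lemma \ref{l6}. Hence $\hm_i$ is approximated in $L^2$ by a local function. The same argument with two distant sites applies to $f^*_{ij}$. The law of large numbers for local functions gives (i) and (ii). Statement (iii) holds because $\hat P_r(\vartheta_0)$ is the law of the $\tanh$ of a compound Poisson variable that has positive jumps.

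In (F), the function $F$ is increasing and strictly concave \cite[Section 3.2]{ACCM}, and $F(y)\ge y/(1+y)$ by linear estimation. If $q,q'$ are positive solutions and $t:=\min_rq_r/q_r'<1$, then $q\ge F(tAq'+\chi)>tq'$, a contradiction. Existence and continuity follow as in Lemma \ref{l6}.

We use \cite[Theorems 1--3]{BR}. They state that the limiting pressure of the reference model is, up to an explicit constant, the maximum over $q\in[0,1]^K$ of
\begin{equation}\label{br}
\frac14\sum_{r,s}\alpha_r\alpha_s\mu_{rs}q_rq_s+\frac12\sum_r\alpha_r\Big(\chi q_r-\int_0^{q_r}F^{-1}\Big).
\end{equation}
They also state that, if $\chi>0$ and the maximizer $q$ is unique, then under $\E\,\hat\Gamma^{\otimes2}$ the mean of $R_r$ tends to $q_r$ and the upper limit of its second moment is at most $q_r^2$. For $\chi>0$ every maximizer of \eqref{br} is interior, so it equals $q(\vartheta)$. Thus $R$ concentrates at $q(\vartheta)$, and so does $M$ by \eqref{nish}. This gives (i) and (ii).

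For (iii) let $T:=\sum_{j\ne i}(\hat J_{ij}+\hat J_{ji})\hm'_j$, where $\hat J$ are the reference couplings and $\hm'$ is computed without site $i\in L_r$. By (i), $T$ converges in law to $\mathcal N(y,y)$ with $y=(Aq(\vartheta))_r$. The planted picture shows that $(\hm_i,T)$ is symmetric, so
\[
\E\Big[\frac{1-\hm_i}{1+\hm_i};\,T>L\Big]=\mathbb P(T<-L)\le e^{-2L}\,\mathbb P(T>L)+o(1).
\]
Take $L$ large and apply Markov's inequality.
\end{proof}

\subsection{Exponential concentration}

Let $\mathcal O_\varepsilon$ be the set of vectors within distance $\varepsilon$ of $q^0$ or of $-q^0$.

\begin{proposition}\label{p8}
For every $\varepsilon>0$ there are $\eta>0$ and a neighborhood of $\vartheta_0$ such that, for each $\vartheta$ in it with $\chi>0$ and all large $N$,
\[
\E\,\hat\Gamma(M\notin\mathcal O_\varepsilon)=\E\,\hat\Gamma^{\otimes2}(R\notin\mathcal O_\varepsilon)\le e^{-\eta N}.
\]
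\end{proposition}

It is essential that $\eta$ does not depend on $\chi$.

\begin{proof}
Consider the sets
\[
\{M_rM_s>q_r^0q_s^0+\varepsilon\},\qquad\{M_rM_s<q_r^0q_s^0-\varepsilon\},\qquad\{|M_r|<q^0_r-\varepsilon\},
\]
with $r$ and $s$ adjacent. Outside their union $M\in\mathcal O_{C\varepsilon}$, because the architecture is connected. So it suffices to treat one such set $E$, which we may assume nonempty.

Let $f^E_{ij}$ be the pair correlations of $\hat\Gamma(\,\cdot\,|E)$. Let $\|f\|^2$ be the average of $\E f_{ij}^2$ over pairs of sites in adjacent layers. We claim that there is $\varepsilon'>0$ with
\begin{equation}\label{far}
\liminf_N\|f^*-f^E\|\ge\varepsilon'\qquad\text{for all $\vartheta$ near $\vartheta_0$ with }\chi>0 .
\end{equation}
For the first two sets, average $f^*-f^E$ over $L_r\times L_s$ and use Lemma \ref{l7}(i). For the third, average $(f^*_{ij}-f^E_{ij})\mathbf 1\{\hm_j>1-\varepsilon/2\}$ over $L_r\times L_s$. The expectation of this average is at least
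\[
\big[q_r(\vartheta)(1-\varepsilon/2)-(q_r^0-\varepsilon)\big]\,\mathbb P(\hm_j>1-\varepsilon/2)-o(1),
\]
and Lemma \ref{l7}(iii) applies.

Now multiply $c$, respectively $\mu$, by a factor $t$ close to $1$. In the planted picture this gives data $Y_t$ that increase with $t$. Let $\varrho(t):=-N^{-1}\E\log\hat\Gamma_t(E)\ge0$. Poisson differentiation, respectively Gaussian integration by parts, gives
\[
\varrho'(t)=\ell(f^*_t)-\ell(f^E_t).
\]

Given $(X,Y_t)$, draw $n$ independent samples from the image of $\hat\Gamma_t(\,\cdot\,|E)$ in the planted picture, and call them $\Xi$. Their conditional law has relative entropy $-n\log\hat\Gamma_t(E)$ with respect to the $n$-fold product of the posterior. Therefore
\begin{equation}\label{info}
I(X;\Xi\,|\,Y_t)\le nN\varrho(t).
\end{equation}
Let $f^\Xi_{ij}:=X_iX_j\,\E[X_iX_j|Y_t,\Xi]$. Suppose that $X_iX_jf_{ij}$ is a function of $(Y_t,\Xi)$. Then
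\begin{equation}\label{pins}
\ell(f^\Xi)-\ell(f)\ge c_0\|f^\Xi-f\|^2 .
\end{equation}
This is Pinsker's inequality in (D) and orthogonality in (F).

The observations added after time $t$ bring information on $X$ at a non-increasing rate. Conditionally on $Y_t$, this rate at time $t'$ is $N(\ell(1)-\ell(f^*_{t'}))$. Conditionally on $(Y_t,\Xi)$ it starts at $N(\ell(1)-\ell(f^\Xi))$. For $\gamma>0$ the chain rule and \eqref{info} give
\begin{align*}
\gamma N\big(\ell(1)-\ell(f^*_{t+\gamma})\big)&\le I(X;Y_{t+\gamma}|Y_t)\le I(X;Y_{t+\gamma}|Y_t,\Xi)+I(X;\Xi|Y_t)\\
&\le\gamma N\big(\ell(1)-\ell(f^\Xi)\big)+nN\varrho(t).
\end{align*}
So for $t\in[1-\gamma,1]$,
\[
\mathcal E:=\ell(f^\Xi)-\ell(f^*_t)\le\ell(f^*_{1+\gamma})-\ell(f^*_{1-\gamma})+n\varrho(t)/\gamma .
\]

Apply \eqref{pins} to $f^*_t$ and to the empirical pair correlation $\bar f$ of the $n$ samples. The latter satisfies $\|\bar f-f_t^E\|\le n^{-1/2}$, and $\ell$ is Lipschitz. We obtain
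\[
\varrho'(t)\ge c_0\|f^\Xi-\bar f\|^2-\mathcal E-Cn^{-1/2}\ge\frac{c_0}3\|f_t^*-f_t^E\|^2-2\mathcal E-Cn^{-1/2}.
\]
Choose $n$ large. Then choose $\gamma$ and the neighborhood small, using Lemma \ref{l7}(ii). By \eqref{far}, the function $\varrho'+2n\varrho/\gamma$ has lower limit at least $c_0\varepsilon'^2/6$ on $[1-\gamma,1]$. Since $\varrho(1-\gamma)\ge0$, integration and Fatou's lemma bound $\liminf_N\varrho(1)$ from below by a positive constant that does not depend on $\vartheta$.

In (D), $\log\hat\Gamma(E)$ changes by $O(1)$ when an edge or a field is added. In (F) it is $O(\sqrt N)$-Lipschitz in the standard Gaussian variables. In both cases deviations of order $N$ from its mean have exponentially small probability. This bounds $\E\,\hat\Gamma(E)$, and \eqref{nish} gives the statement on $R$.
\end{proof}

We now leave the Nishimori line. Set
\[
\tilde\sigma_i:=\sigma_i-m_i,\qquad C_{ij}:=\langle\tilde\sigma_i\tilde\sigma_j\rangle,\qquad Q:=\frac1N\sum_i\tilde\sigma_i\tilde\sigma_i' .
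\]

\begin{proposition}\label{p9}
Let $\varepsilon>0$ be small. If $\lambda$ is close enough to $\lambda_0$ and $\chi>0$ is small enough, then with probability tending to one under $\E\,\Gamma_+^{\otimes2}$,
\[
|M-q^0|\le\varepsilon,\qquad|R-q^0|\le\varepsilon,\qquad|Q|\le\varepsilon,\qquad\frac1N\sum_i(m_i-\hm_i)^2\le\varepsilon .
\]
Moreover, let $l$ be a uniformly chosen site. Every limit in law of the empirical measure of $(\hm_j,m_j,C_{jl})_{j\in L_r}$ is almost surely symmetric.
\end{proposition}

\begin{proof}
With probability tending to one, the two Hamiltonians differ uniformly by at most $C(\delta+\sqrt\chi)N$. So $\Gamma\le e^{\eta N/4}\hat\Gamma$ when $\delta$ and $\chi$ are small, with $\eta$ as in Proposition \ref{p8}. Thus $M,R\in\mathcal O_\varepsilon$ with high probability under $\E\,\Gamma^{\otimes2}$. By spin flip symmetry $\Gamma(M_1>0)\to1/2$, and under $\Gamma_+$ the magnetization is within $\varepsilon$ of $+q^0$.

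In the planted picture a sample from $\Gamma$ is independent of $X$ given $Y$. The posterior covariances vanish on average by Lemma \ref{l7}(i). Hence
\begin{equation}\label{proj}
M_r(\sigma)-\frac1{N_r}\sum_{i\in L_r}\sigma_i\hm_i\longrightarrow0\qquad\text{in probability under }\E\,\Gamma .
\end{equation}
It follows that, under $\E\,\Gamma_+^{\otimes2}$,
\[
\hat Q_r:=\frac1{N_r}\sum_{i\in L_r}(\sigma_i-\hm_i)(\sigma_i'-\hm_i)=R_r-M_r(\sigma)-M_r(\sigma')+q_r(\vartheta)+o(1).
\]
So $\hat Q_r\le5\varepsilon$ with high probability, if $|q(\vartheta)-q^0|\le\varepsilon$.

All moments $\langle\hat Q_r^n\rangle$ are sums of squares, so they are nonnegative. For odd $n$ this gives
\[
\E\,\Gamma_+^{\otimes2}(\hat Q_r<-10\varepsilon)\le2^{-n}+o(1).
\]
Hence $|\hat Q_r|\le10\varepsilon$ with high probability, which bounds $R_r-q_r^0$. The average of $(m_i-\hm_i)^2$ over $L_r$ equals $\langle\hat Q_r\rangle$. The Cauchy--Schwarz inequality then gives $|Q|\le C\sqrt\varepsilon$ with high probability. Renaming $\varepsilon$ proves the first statement.

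By \eqref{proj}, the condition $M_1>0$ can be replaced by $\sum_{i\in L_1}\sigma_i\hm_i>0$, at a cost $o(1)$ in total variation. After this replacement the triple at site $j$ becomes $X_jb_j$ in the planted picture, where $b_j$ is a function of $Y$. There is also a common sign $X_l$ in the last entry, which does not affect symmetry. For a bounded $\varphi$, the average of $\varphi(X_jb_j)$ is affine in $X$. By Lemma \ref{l7}(i) it concentrates around its posterior mean. This mean is the integral of $\varphi$ against a symmetric measure, because the first entry of $b_j$ is $\E[X_j|Y]$.
\end{proof}

\section{Proofs}\label{s4}

\subsection{Proof of Theorem \ref{t1}}

Let $\mathsf T$ be the Galton--Watson tree of depth $k$ in which a vertex of layer $r$ has Poisson$(d_{rs})$ children in layer $s$. Its edges carry signs, and its vertices of depth less than $k$ carry auxiliary fields. We call \emph{leaves} the vertices of depth $k$. Given values $m_j$ at the leaves, let $\Psi(m)$ be the value at the root produced by the recursion \eqref{cav}. It ignores the auxiliary fields.

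Give the leaves independent triples $(\hm_j,m_j,v_j)$, with a law $\sP_s$ in layer $s$ and $v$ bounded. Write $\|v\|^2:=\sum_s\alpha_s\int v^2d\sP_s$. We call $\sP$ \emph{$\varepsilon$-admissible} if each $\sP_s$ is symmetric with first marginal $\hat P_s(\vartheta)$, and $\|m-\hm\|^2\le\varepsilon$. We use the same term for laws of pairs $(\hm,m)$.

\begin{lemma}\label{l10}
There are $k$ and $\varepsilon_0>0$ with the following property. If $|\lambda-\lambda_0|\le\varepsilon_0$, $0\le\chi\le\varepsilon_0$ and $\sP$ is $\varepsilon_0$-admissible, then for every layer of the root
\[
\E\Big(\sum_j\partial_j\Psi(m)\,v_j\Big)^2\le\frac14\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Consider a vertex at height $n\ge1$ above the leaves. Let $\hh=\atanh\hm$ be its field in the reference recursion and $h$ its field in the recursion \eqref{cav}. Let $w:=\sum_jv_j\,\partial h/\partial m_j$. Then $|w|\le C\sum_j|v_j|$.

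Reversing the sign of an edge, or the whole triple of the child, reverses the contribution of that child to $(\hh,h,w)$. Averaging the density $(1+\theta\tau)(1+\hm)$ over the simultaneous reversal gives $1+\theta\tau\hm$. So the contributions are symmetric, and by induction $(\hm,h,w)$ is symmetric at every height.

For $\eta\in(0,1)$ define, with $\E_r$ referring to a vertex of layer $r$ at height $n$,
\[
\mathcal N_n:=\sum_r\omega_r\E_r[(1-\hm^2)w^2],\qquad b_n:=\sum_r\E_r\big[w^2;\,|h-\hh|>\eta\big].
\]
At height $n+1$ we have $w=\sum_i\gamma_iw_i$, a sum over the children, where
\[
\gamma_i=\tau_i\tanh\beta\,\frac{1-\tanh^2h_i}{1-\tanh^2\beta\,\tanh^2h_i}.
\]
Let $\hat\gamma_i$ be the same expression with $\hat\beta$ and $\hh_i$. Apply Lemma \ref{l4}(iii) with $y=\hat\gamma w$ and $p=\tau\theta\hm$, and with $y=0$ for the auxiliary fields. The integrand there equals $k_{rs}(\hm^2)(1-\hm^2)w^2$. By \eqref{stab}, the quantity $\mathcal N_{n+1}$ computed with $\hat\gamma$ in place of $\gamma$ is at most $\kappa\mathcal N_n$.

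We always have $|\gamma_i-\hat\gamma_i|\le2$. If $|h_i-\hh_i|\le\eta$ we have $|\gamma_i-\hat\gamma_i|\le C(\eta+\delta)(1-\hm_i^2)$. Hence
\begin{equation}\label{step}
\sqrt{\mathcal N_{n+1}}\le\big(\sqrt\kappa+C(\eta+\delta)\big)\sqrt{\mathcal N_n}+C\sqrt{b_n}.
\end{equation}
Fix $\eta$ so that the factor in parentheses is at most some $\kappa'<1$ for all small $\delta$.

To estimate $b_n$, fix a leaf $j$ below the vertex. Each edge contracts fields by a factor $\theta_*<1$. So, whatever the triple at $j$ is,
\[
|h-\hh|\le C\theta_*^{\,n}+C\Big(\delta\cdot\#\text{edges}+\#\text{auxiliary fields}+\sum_{j'\ne j}|m_{j'}-\hm_{j'}|\Big),
\]
where the counts refer to the subtree of the vertex. Choose $n_0$ with $C\theta_*^{\,n_0}\le\eta/2$. Given the shape of the tree, the expression in parentheses is independent of $v_j$. The bound $w^2\le C\,\#\text{leaves}\cdot\sum_jv_j^2$ and Markov's inequality then give
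\[
b_n\le C_n(\delta+\chi+\sqrt{\varepsilon_0})\,\|v\|^2\qquad\text{for }n\ge n_0 .
\]
Also $\mathcal N_{n_0}\le C_{n_0}\|v\|^2$.

At the root $\sum_j\partial_j\Psi\,v_j=(1-\tanh^2h)\,w$, whose second moment is at most $C(\mathcal N_k+b_k)$. Iterate \eqref{step} from $n_0$ to $k$. Choose $k$ so that $\kappa'^{\,k-n_0}$ is small enough, and then choose $\varepsilon_0$ small.
\end{proof}

We fix this $k$ for the rest of the proof.

\paragraph{The fixed point.}
Let $\Phi$ act on laws of pairs $(\hm,m)$ by running $\hat{\mathcal T}_\vartheta$ on the first entry and $\mathcal T_\beta$ on the second, with the same edges. Let $\mathcal S$ be the compact set of $\varepsilon_0$-admissible laws of pairs.

Couple two elements of $\mathcal S$ conditionally independently given $\hm$. This gives a symmetric triple $(\hm,m,m')$. Apply Lemma \ref{l10} to $(\hm,(1-t)m+tm',m-m')$ and integrate over $t\in[0,1]$:
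\begin{equation}\label{half}
\|\Psi(m)-\Psi(m')\|\le\tfrac12\|m-m'\| .
\end{equation}
The triple at the root is again symmetric. Moreover $\Psi(\hm)$ differs from the reference value at the root by at most $C(\delta+\sqrt\chi)$ in $L^2$. Taking $m'=\hm$ in \eqref{half} shows that $\Phi^k$ maps $\mathcal S$ into itself when $\delta$ and $\chi$ are small.

So \eqref{half} can be iterated. All orbits of $\Phi^k$ in $\mathcal S$ converge to one fixed point $\sP^\chi$, which satisfies
\begin{equation}\label{close}
\|m-\hm\|\le C(\delta+\sqrt\chi).
\end{equation}
By \eqref{close}, $\Phi\sP^\chi$ also lies in $\mathcal S$. It is fixed by $\Phi^k$, so $\Phi\sP^\chi=\sP^\chi$. By uniqueness and continuity, $\sP^\chi\to\sP^0$ as $\chi\to0$.

Let $P$ be the second marginal of $\sP^0$. Starting the iteration from $m=\hm$ proves statement 1. The positivity of $\int m\,dP_r$ follows from \eqref{close}.

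\paragraph{The cavity system.}
Let $\varepsilon\le\varepsilon_0$ be small, to be chosen below. Take $\lambda$ and $\chi>0$ as in Proposition \ref{p9}. Given any subsequence, extract a further one along which two limits exist. First,
\[
\E\langle Q^2\rangle=\frac1{N^2}\sum_{j,l}\E\, C_{jl}^2\longrightarrow\Delta .
\]
Second, the empirical measures of $(\hm_j,m_j,C_{jl})_{j\in L_r}$, with $l$ uniform, converge jointly in law to a random family $\sP$. By Lemma \ref{l7} and Proposition \ref{p9}, $\sP$ is almost surely $\varepsilon$-admissible. Also $\E\|v\|^2=\Delta$.

Choose a uniform site $o$ in a given layer. Reveal all edges and auxiliary fields incident to the sites at distance less than $k$ from $o$, which we call interior sites. The revealed structure converges in law to $\mathsf T$. Condition on it being a given tree $T$. Erase the revealed edges and fields, and mark the remaining system with primes.

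The primed system is the original one conditioned on a uniformly chosen tuple of sites having no edges and no fields. The density of its law is the number of such tuples divided by the mean of that number, and this ratio tends to $1$ in probability. Hence, \emph{whatever $T$ is}, the primed system has the law of the original one up to $o(1)$ in total variation. Given the primed system, the leaves are independent and uniform in their layers, again up to $o(1)$.

The measure $\Gamma_+$ is $\Gamma'_+$ reweighted by the edges of $T$. Under $\Gamma_+'$ the interior spins are uniform and independent of the others up to $o(1)$, because $M_1$ stays away from $0$. Let $Z$ be the partition function of $T$ as a multilinear function of the leaf spins, and let $Z_o$ be the same sum with $\sigma_o$ inserted. Then $\Psi=Z_o/Z$. Up to errors that vanish in probability,
\[
m_o=\frac{\langle Z_o\rangle'}{\langle Z\rangle'},\qquad
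C_{ol}=\frac{\langle Z_o\tilde\sigma_l\rangle'}{\langle Z\rangle'}-\frac{\langle Z_o\rangle'\langle Z\tilde\sigma_l\rangle'}{\langle Z\rangle'^{\,2}},
\]
where the spins inside $\langle\cdot\rangle'$ are centered at $m'$.

Expand $Z$ and $Z_o$ around $m'$, and write $\tilde\sigma_I:=\prod_{j\in I}\tilde\sigma_j$ for a set $I$ of leaves. We get
\begin{align}
|m_o-\Psi(m')|&\le C_T\sum_{|I|\ge2}|\langle\tilde\sigma_I\rangle'|+o(1),\label{e1}\\
\Big|C_{ol}-\sum_j\partial_j\Psi(m')\,C'_{jl}\Big|&\le C_T\sum_{|I|\ge2}\Big(|\langle\tilde\sigma_I\tilde\sigma_l\rangle'|+|\langle\tilde\sigma_I\rangle'|\sum_j|C'_{jl}|\Big)+o(1).\label{e2}
\end{align}
Here and below $C_T\le e^{C|T|}$, where $|T|$ is the number of vertices. The size of a Poisson tree of fixed depth has all exponential moments, so $\E C_{\mathsf T}<\infty$.

\paragraph{Vanishing of the covariances.}
We use the identity
\[
\frac1{N^n}\sum_{i_1,\dots,i_n}\langle\tilde\sigma_{i_1}\cdots\tilde\sigma_{i_n}\rangle^2=\langle Q^n\rangle .
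\]
Restricting the indices to given layers only decreases the left side. Since $|Q|\le\varepsilon$ with high probability, for $|I|\ge2$ we have
\[
\E\big(\langle\tilde\sigma_I\tilde\sigma_l\rangle'\big)^2\le C_T\,\E\langle Q^{|I|+1}\rangle+o(1)\le C_T\,\varepsilon\Delta+o(1).
\]
Next fix the position of a leaf $j$, which may belong to $I$. The average of $(\langle\tilde\sigma_I\rangle')^2$ over the positions of the other leaves is at most $C_T\langle|Q|\rangle'$, uniformly in the position of $j$. Hence
\[
\E\big[(\langle\tilde\sigma_I\rangle')^2\,C'^{\,2}_{jl}\big]\le C_T\,\varepsilon\Delta+o(1).
\]

Square \eqref{e2} and let $N\to\infty$ for each fixed $T$. Then average over $T$, which is legitimate because $C_{ol}^2\le1$. The limit $\sP$ of the primed system does not depend on $T$, so Lemma \ref{l10} applies conditionally on $\sP$. Averaging over the layer of $o$ gives
\[
\Delta\le2\cdot\tfrac14\,\Delta+C\varepsilon\Delta .
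\]
We choose $\varepsilon$ with $C\varepsilon<1/2$ and conclude that $\Delta=0$.

\paragraph{Identification of the marginals.}
Since $\Delta=0$, the right side of \eqref{e1} vanishes in probability. The same expansion applies to the reference model, by Lemma \ref{l7}(i). From now on let $\sP$ denote only its marginal on $(\hm,m)$.

Repeat the cavity construction with several independent roots $o_1,\dots,o_n$ in layers $r_1,\dots,r_n$. For continuous functions $\varphi_a$, the limit of $\E\prod_a\varphi_a(\hm_{o_a},m_{o_a})$ can be computed in the full system or in the primed one. This gives
\[
\E\prod_a\int\varphi_a\,d\sP_{r_a}=\E\prod_a\int\varphi_a\,d(\Phi^k\sP)_{r_a}.
\]
So $\sP$ and $\Phi^k\sP$ have the same law. Since $\sP\in\mathcal S$, iteration yields $\sP=\sP^\chi$ almost surely.

The subsequence was arbitrary, so the empirical law of $(m_i)_{i\in L_r}$ converges to the second marginal of $\sP^\chi_r$. This empirical law does not involve $\chi$. Letting $\chi\to0$ identifies its limit as $P_r$. Together with $\Delta=0$ this proves statement 3.

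\paragraph{The pressure.}
We follow the scheme of \cite{ASS}. Changing the layer sizes by $o(N)$ changes $\E p_N$ by $o(1)$, so we may let the system grow one site at a time. Let $Z_N$ be the partition function. Let $\tilde Z_N$ be that of the $N$-site system with intensities $c_{rs}/(N+1)$. The laws of these two systems are at total variation distance $o(1)$.

The system $Z_{N+1}$ arises from $\tilde Z_N$ by adding a site, say in layer $r$. The system $Z_N$ arises from $\tilde Z_N$ by adding a Poisson number of edges with bounded mean. Both ratios of partition functions are Gibbs averages of even functions of finitely many uniformly chosen spins. They can thus be computed under $\Gamma_+$, where these spins are asymptotically independent with means drawn from $P$. Therefore
\begin{align*}
\E\log\frac{Z_{N+1}}{\tilde Z_N}&=\sum_sd_{rs}\log\cosh\beta_{rs}+\E\log\sum_{\sigma=\pm1}\prod_s\prod_{k\le D_{rs}}(1+\sigma p_{rs,k})+o(1),\\
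\E\log\frac{Z_N}{\tilde Z_N}&=\sum_{r,s}\frac{\alpha_rd_{rs}}2\big(\log\cosh\beta_{rs}+\E\log(1+p_{rs}m_r)\big)+o(1).
\end{align*}
Summing the increments gives $\E p_N\to\mathcal B(P)$. Exponential concentration of $p_N$ and the Borel--Cantelli lemma complete the proof. \qed

\subsection{Proof of Proposition \ref{p2}}

The symmetry of $\sP^0_r$ gives $\int(1-\hm)(\hm-m)\,d\sP_r^0=0$. Hence the sum in the statement equals $\|m-\hm\|^2$. Apply \eqref{close} with $\chi=0$. \qed

\subsection{Proof of Theorem \ref{t3}}

\paragraph{The linearized equations.}
Let $t_r:=\tanh y_r$. Let $D_1,D_2,D_3$ be the diagonal matrices with entries $\E(1-t_r^2)$, $\E\,t_r(1-t_r^2)$ and $\E\,t_r^2(1-t_r^2)$. The Jacobian of the right side of \eqref{rs} with respect to $(\bar m,\bar q)$ is
\[
\mathcal J=\begin{pmatrix}D_1A&-D_2B\\2D_2A&(D_1-3D_3)B\end{pmatrix}.
\]
At $\lambda_0$ and $(x,x)$ we have $B=A$ and $D_2=D_3$. Then $\mathcal J$ acts as $(D_1-D_3)A$ on the diagonal subspace, and as $(D_1-2D_3)A$ on the quotient.

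The entries of $D_1-D_3$ are $F'((Ax)_r)$. Strict concavity of $F$ gives $(D_1-D_3)Ax<x$, so $\rho((D_1-D_3)A)<1$. The entries of $D_1-2D_3$ equal $-\int\sech''\,dG_r$, where $G_r$ is $e^{-y}$ times the law of $y_r$. The measure $G_r$ is a multiple of a centered Gaussian, so these entries are positive by the Fourier argument of Lemma \ref{l4}. Thus $0\le D_1-2D_3\le D_1-D_3$, and $\rho(\mathcal J)<1$.

The implicit function theorem now gives the solution of \eqref{rs}. The matrices $1-\mathcal J$ and $1-(D_1-D_3)B$ have bounded inverses near $\lambda_0$.

\paragraph{The cavity expansion.}
Write $\nu:=\E\langle\cdot\rangle$, and set
\[
\xi_a:=M(\sigma^a)-\bar m,\qquad\xi_{ab}:=R(\sigma^a,\sigma^b)-\bar q,\qquad\Delta_N:=\nu(|\xi_1|^2+|\xi_{12}|^2).
\]
By Proposition \ref{p9}, for $\lambda$ close to $\lambda_0$ all third absolute moments of these variables are at most $C\varepsilon\Delta_N+o(1)$.

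Fix $i\in L_r$. Removing $\sigma_i$ from the condition $M_1>0$ changes $\nu$ by $o(1)$. Interpolate between the field acting on $\sigma_i$ and an independent copy of $y_r$, as in \cite[Sections 1.6 and 1.8]{Tal}: the centered parts are mixed with weights $\sqrt t$ and $\sqrt{1-t}$, and the means with weights $t$ and $1-t$.

Let $\psi$ be a function of $\sigma_i^1,\dots,\sigma_i^n$ with zero mean at $t=0$. Let $\psi_I$ be the mean of $\psi\prod_{a\in I}\sigma_i^a$ at $t=0$. Let $f$ be linear in the $\xi$'s of the first $n$ replicas. Gaussian integration by parts and Taylor's formula in $t$ give
\begin{equation}\label{tal}
\nu(\psi f)=\nu(\Lambda f)+O(\varepsilon\Delta_N)+o(1),
\end{equation}
where
\begin{align*}
\Lambda:={}&\sum_{a\le n}\psi_a(A\xi_a)_r-n\psi_{n+1}(A\xi_{n+1})_r+\sum_{a<b\le n}\psi_{ab}(B\xi_{ab})_r\\
&-n\sum_{a\le n}\psi_{a,n+1}(B\xi_{a,n+1})_r+\frac{n(n+1)}2\,\psi_{n+1,n+2}(B\xi_{n+1,n+2})_r .
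\end{align*}
Indeed, each derivative in $t$ produces one factor $\xi+O(1/N)$. By Gronwall's lemma the interpolated averages of nonnegative functions are at most a constant times their $\nu$-averages. So the Taylor remainder is bounded by third moments, and so is the error made by returning from $t=0$ to $\nu$ in the linear term.

We average \eqref{tal} over $i\in L_r$ and use it three times.
\begin{enumerate}
\item Take $\psi=(\sigma_i^1-\sigma_i^2)(\sigma_i^3-\sigma_i^4)$. Its average is the $r$-th entry of $\zeta:=\xi_{13}-\xi_{14}-\xi_{23}+\xi_{24}$, and $\Lambda=((D_1-D_3)B\zeta)_r$. Letting $f$ range over the entries of $\zeta$ gives $\nu(|\zeta|^2)\le C\varepsilon\Delta_N+o(1)$.
\item Take $n=3$, with $\psi=\sigma_i^1-\sigma_i^2$ and with $\psi=2(\sigma_i^1-\sigma_i^2)\sigma_i^3$. Their averages form the vector $\zeta':=(\xi_1-\xi_2,\,2(\xi_{13}-\xi_{23}))$. By step 1 we may replace $\xi_{14}-\xi_{24}$ by $\xi_{13}-\xi_{23}$ in $\Lambda$, and the $\Lambda$'s then form $\mathcal J\zeta'$. Letting $f$ range over the entries of $\zeta'$ gives $\nu(|\zeta'|^2)\le C\varepsilon^{1/2}\Delta_N+o(1)$.
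\item Take $n=2$, with $\psi=\sigma_i^1-\bar m_r$ and with $\psi=\sigma_i^1\sigma_i^2-\bar q_r$. By step 2 we may replace every $\xi_a$ by $\xi_1$ and every $\xi_{ab}$ by $\xi_{12}$ in $\Lambda$, and the $\Lambda$'s then form $\mathcal J(\xi_1,\xi_{12})$. Letting $f$ range over the entries of $(\xi_1,\xi_{12})$ gives $\Delta_N\le C\varepsilon^{1/4}\Delta_N+o(1)$.
\end{enumerate}
For small $\varepsilon$ we conclude that $\Delta_N\to0$.

\paragraph{The pressure.}
For $v=\mu$, formula \eqref{prs} is the solution of \cite{ACCM,BR}, obtained from \eqref{br} as $\chi\to0$. Move $v$ along a segment that starts at $\mu$. The derivative of $\E p_N$ is
\[
\frac1{4N^2}\sum_{r,s}N_rN_s\,\dot v_{rs}\big(1-\nu(R_rR_s)\big)+o(1)\longrightarrow\frac14\sum_{r,s}\alpha_r\alpha_s\dot v_{rs}(1-\bar q_r\bar q_s).
\]
This is also the derivative of \eqref{prs}, because that expression is stationary in $(\bar m,\bar q)$ at a solution of \eqref{rs}. Dominated convergence gives convergence in mean, and Gaussian concentration gives almost sure convergence. \qed

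\section{Conclusions and perspectives}\label{s5}

For the machines covered by Theorems \ref{t1} and \ref{t3}, the ordered part of the Nishimori line lies in the interior of the replica symmetric phase. The exact identities are used only on the reference model. There they produce two estimates that survive a perturbation: an exponential bound on the overlap and a strict contraction of the cavity recursion.

Three limitations remain. The neighborhoods are not explicit, and we do not locate the boundary at which replica symmetry breaks. We have worked without external fields. Finally, diluted machines with several layers and some $\theta_{rs}^2>2/3$ are not covered in general. For them the proof applies unchanged at every ordered point where the nonzero symmetric fixed points satisfy \eqref{stab}, but we have not proved a contraction estimate valid at all such points.

\end{document}
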